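# Every smooth intersection of a quadric and a cubic in $\mathbb P^5$ is birationally rigid

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$. A Fano variety of Picard rank one is *birationally rigid* if it is the only Mori fibre space in its birational class.

Let $V=Q\cap F\subset\mathbb P^5$ be a smooth intersection of a quadric and a cubic. Its birational geometry was first studied by Fano. Iskovskikh and Pukhlikov [Is, IP] proved that a **general** $V$ is birationally rigid. Their proof needs conditions on the normal bundles of lines and on plane sections (compare [CG]).

Rigidity of every smooth $V$ has remained open [DO]. It is the one case missing from the classification of birationally rigid quasismooth Fano threefold weighted complete intersections [Ok, §1]. The weaker statement that every smooth $V$ is irrational was obtained recently in [At].

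**Theorem.** *Every smooth intersection $V$ of a quadric and a cubic in $\mathbb P^5$ is birationally rigid. The group $\operatorname{Bir}V$ is generated by $\operatorname{Aut}V$ and by birational involutions attached to*

1. *the lines on $V$;*
2. *the conics on $V$ whose plane lies in $Q$;*
3. *the special points of $V$, defined in §3.*

This completes that classification. The first two kinds of involution are classical. The third is new, and shows that on some smooth $V$ a point is a maximal centre.

**Method.** The obstacle is the "difficult case" of Grinenko's paper on the double quadric [Gr]: every natural test surface through the centre of a maximal singularity contains a base line. Grinenko follows the line through the tower of blow-ups and plays its normal bundle against the Noether–Fano inequality. In §6 we iterate this idea, which leaves three weighted blow-ups. These are excluded on hyperplane sections in §§7–9. The use of Kawakita's theorem follows [CG], and Lemma 2.1 is a form of the negativity test of [CPR, CP].

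## 2. Preliminaries

Put $H=-K_V$, so that $H^3=6$ and $\operatorname{Pic}V=\mathbb ZH$. No surface in $V$ lies in a $\mathbb P^3$. The quadric $Q$ has rank at least 5, and its vertex, if any, is not on $V$.

Since $N_{V/\mathbb P^5}(-1)$ is ample, every hyperplane section has isolated singularities. In particular,
$$T_pV\text{ is not constant along any curve.}\tag{2.1}$$
For a line $l\subset V$, the bundle $N_l^*(1)$ is globally generated of degree 3. Hence
$$N_l^*\cong\mathcal O\oplus\mathcal O(1)\quad\text{or}\quad\mathcal O(-1)\oplus\mathcal O(2).\tag{2.2}$$

**Coordinates.** At a point $P=(1:0:\dots:0)$ of $V$ we use coordinates $x_0,x,y,z,w_1,w_2$ with
$$Q=x_0w_1+q,\qquad F=x_0^2w_2+x_0f+g.$$
Here $q,f,g$ do not involve $x_0$, and $q$ does not involve $w_1$. Setting $x_0=1$ makes $x,y,z$ local coordinates on $V$.

Let $q_0,f_0,g_0$ be the restrictions to $\Lambda=T_PV=\{w_1=w_2=0\}$. Note that $q_0\ne0$. The *tangent pencil* consists of the sections $\Sigma_t=\{w_2=tw_1\}$ and $T=\{w_1=0\}$ of $V$.

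**Residual cubics.** Let $\Pi\subset Q$ be a plane, let $\Gamma=\Pi\cap V$, and let $\Sigma$ be cut out by a hyperplane containing $\Pi$. The quadric $Q\cap\langle\Sigma\rangle$ has rank 3 or 4. Its planes residual to $\Pi$ cut on $\Sigma$ a pencil of plane cubics $\Gamma'\equiv H-\Gamma$.

The general $\Gamma'$ is smooth. By Bertini we need only check a base point $p$, and there the planes span $T_pQ\neq T_pF$.

**Conventions.** Strict transforms of surfaces are normalized, and we use Mumford's intersection numbers. Curves and their strict transforms share a name, as do $H$ and its pullbacks. We often use Zariski's lemma: an effective divisor with nonpositive degree on each of its components has negative semidefinite support.

**Lemma 2.1.** *On a normal projective surface let $H\equiv B+G$ be nef and big, with $B,G$ effective and $\operatorname{Supp}B$ negative semidefinite. Then no effective $M\equiv H$ satisfies $M\ge(1+\varepsilon)G$ with $\varepsilon>0$.*

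*Proof.* Put $R=M-G\equiv B$, and cancel common components to get $R'\equiv B'$. Then $0\ge B'^2=B'\cdot R'\ge0$. So $B'$ is orthogonal to every component of $B$ and of $R'$, hence to $G$ and $H$. By the Hodge index theorem $B'=0$. Thus $B=R\ge\varepsilon G$, which gives $H^2\le0$, a contradiction. ∎

**Lemma 2.2.** *Let $M$ be an effective $\mathbb Q$-divisor with multiplicity $\mu$ along a smooth rational curve $C$ in the smooth locus of a threefold.*

(a) *If $N_C^*=\mathcal O(i)\oplus\mathcal O(j)$ with $i\le j$, then $M\cdot C+j\mu\ge0$.*

(b) *Suppose $C\subset V$ is a line and $M\equiv H$. Let $v$ be a monomial valuation with positive real weights $(1,a,b)$, $a\le b$, in local coordinates whose first axis is $C$. Then $v(M)\le1+2\mu+b\mu$.*

*Proof.* Clear denominators. The leading term of $M$ along $C$ is a nonzero section of $\operatorname{Sym}^\mu N_C^*\otimes\mathcal O(M)$, which gives (a). In (b), this section vanishes to order at most $1+2\mu$ at the origin, by (2.2). ∎

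**Reduction.** For a mobile system $\mathcal M\subset|nH|$, let $M$ be $1/n$ times a general member. We use two known results.

* [Co] Every Mori fibre space $X$ carries a mobile system with the following property. If $\mathcal M$ is its transform under a birational map $\chi:V\dashrightarrow X$ and $(V,\frac1n\mathcal M)$ is canonical, then $\chi$ is an isomorphism.
* [Co, Ka] If $(V,\frac1n\mathcal M)$ is not canonical, then either $\operatorname{mult}_CM>1$ for some curve $C$, or $v(M)>a+b$ for the valuation $v$ of a weighted blow-up of a point. The weights are $(1,a,b)$, with $a\le b$ coprime.

Compose $\chi$ with the involutions of §3 so that $n$ is minimal. **From §4 on we assume that none of these involutions lowers $n$.** The Theorem follows once both alternatives are excluded.

## 3. The involutions

**Lemma 3.1.** *Let $Y\to V$ be the blow-up of a point or a smooth curve, with exceptional divisor $E$. Let $\tau\in\operatorname{Bir}V\setminus\operatorname{Aut}V$ be an involution that is an isomorphism in codimension one on $Y$. If $\operatorname{ord}_EM$ exceeds the discrepancy of $E$, then $\tau$ lowers $n$.*

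*Proof.* The involution $\tau_*$ of $\operatorname{Pic}Y$ fixes $K_Y$ but not $H$. So $\tau_*E=-E-kK_Y$, and $k>0$ because $\tau_*E$ is effective. The class of $\mathcal M$ on $Y$ is $-nK_Y-\delta E$ with $\delta>0$. Its image has degree $n-k\delta$. ∎

An automorphism of $V$ of order two that fixes a surface pointwise is a reflection of $\mathbb P^5$. *The centre of such a reflection is not on $V$.* Otherwise $Q$, being semi-invariant under $x_0\mapsto-x_0$ and smooth at the centre, would be divisible by $x_0$.

### Lines

On the blow-up of a line $l$, the system $|-K|$ defines a morphism of degree 2 onto $\mathbb P^3$. Birational maps between relative minimal models are isomorphisms in codimension one [KM, 3.52]. This applies to the covering involution $\tau_l$.

Suppose $\tau_l$ were linear. We could make it fix the four forms $y_i$ vanishing on $l$ and act diagonally on the other coordinates $x_0,x_1$. Write $Q=x_0a_0(y)+x_1a_1(y)+q'(y)$, where $a_0,a_1\ne0$. Semi-invariance forces $q'=0$, so $\operatorname{rank}Q\le4$, which is false. Thus Lemma 3.1 applies.

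### Conics

Let $C$ be a smooth conic in a plane $\Pi\subset Q$, and write $\Pi\cap V=C+l$. The blow-up of $C+l$ has only isolated $cA$ singularities. Its anticanonical system fibres it over $\mathbb P^2$ by residual cubics, and the divisor over $l$ is a rational section.

Let $\tau_C$ be the fibrewise inversion with respect to this section. It is an isomorphism in codimension one by [KM, 3.52], and it fixes the section. So it is also an isomorphism in codimension one on $\operatorname{Bl}_CV$.

At most three of its four fixed points on a general fibre lie on exceptional divisors, so it fixes a surface of $V$ pointwise. If it were linear, it would be a reflection acting nontrivially on a smooth plane cubic in $V$. The centre would lie on that cubic, which is impossible. Thus Lemma 3.1 applies.

### Special points

Suppose that at $P$ we have $q_0=z\ell_1$ and $f_0=z\ell_2$, with independent linear forms $\ell_1,\ell_2$. Let $o\in\mathbb P^2_{x,y,z}$ be the point $\ell_1=\ell_2=0$, and let $l\subset\Lambda$ be the corresponding line through $P$. We call $P$ **special** if $l\subset V$, that is, if $g_0(o)=0$.

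Consider the 3-spaces
$$\Lambda_{t,s}=\{w_2=tw_1,\ \ell_2=t\ell_1+sw_1\}\supset l.$$
On $\Lambda_{t,s}$ we have $f-tq=w_1\lambda$. Here $\lambda=sz+\lambda_t$, and the coefficients of the linear form $\lambda_t$ depend only on $t$. Eliminating $x_0=-q/w_1$ turns $V\cap\Lambda_{t,s}$ into the plane cubic $g-q\lambda=0$.

If $z$ is proportional to some $\ell_2-t_0\ell_1$, delete the line $t=t_0$ from the $(t,s)$-plane. We obtain a family of plane cubics $\mathcal C\to U$. Its open subset $w_1\ne0$ is $V\setminus(T\cup\Sigma_{t_0})$. The complement is given, on the lines $\ell_2=t\ell_1$, by
$$g_0-z\ell_1\lambda_t-sz^2\ell_1=0.\tag{3.1}$$
On these lines $\ell_1$ vanishes only at $o$. The set $\{z=g_0=0\}$ is finite, since $V$ contains no plane. So (3.1) has one component birational to $\mathbb P^2$, which is the exceptional divisor $E$ of $Y=\operatorname{Bl}_PV$. If $P$ is special, there is exactly one more component, the section $O=\{o\}\times U$.

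**Lemma 3.2.** *In this situation, if $P$ is not special then $\operatorname{mult}_PM\le2$. If $P$ is special, the fibrewise inversion $\tau_P$ with respect to $O$ is not in $\operatorname{Aut}V$ and is an isomorphism in codimension one on $Y$.*

*Proof.* If $P$ is not special, (3.1) has three distinct roots with $q_0\ne0$ for general $(t,s)$. The fibres then form a covering family of curves of degree at most 6 with three branches through $P$. This gives the bound.

Now let $P$ be special.

*The point $o$ is smooth on all but finitely many fibres.* Take differentials at $o$ in the directions normal to $l$. The fibre is singular at $o$ exactly when $dg=\lambda(o)\,dq$ on $\Lambda_{t,s}$.

If $z(o)\neq0$, write $dg=c_1dw_1+c_2dw_2+c_3dq+c_4df$. The conditions become
$$\lambda(o)=c_3+tc_4,\qquad c_1+tc_2+\lambda(o)c_4=0.$$
Infinitely many solutions would force $c_2=-c_4^2$ and $c_1=-c_3c_4$. Then $dF=c_3dQ$ at the point $x_0=-c_4$ of $l$, contradicting smoothness.

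If $z(o)=0$, then $dq,df\in\langle dw_1,dw_2\rangle$. Modulo this span, $dg=c_3d\ell_1+c_4d\ell_2$ is nonzero by (2.1). The first condition is $c_3+tc_4=0$, which determines $t$. The second then determines $s$.

*The map $\tau_P$ is regular over the generic point of each curve $\Delta\subset U$.* Suppose $t$ is nonconstant on $\Delta$. Then $\mathcal C$ is regular over that point: use the previous step along $O$, and $\partial/\partial s$ at the other points of (3.1). So $\mathcal C$ is the minimal regular model there.

Suppose $\Delta=\{t=c\}$. The fibre is integral because $\Sigma_c$ is, and $O$ is a smooth point of it. So $\mathcal C$ is a Weierstrass model there. In both cases inversion is regular.

*The remaining divisors.* The only prime divisors of $Y$ not seen on $\mathcal C$ are $T$ and $\Sigma_{t_0}$. On them, $s/t^2$ and $s$ respectively define pencils of residual cubics, whose general members are smooth. So each is the unique component of genus one in the corresponding fibre of the minimal regular model, and is preserved. Since $\tau_P$ fixes $O$, it is an isomorphism in codimension one on $Y$.

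As for conics, $\tau_P$ fixes a surface pointwise. If it were linear, its centre would lie in every general $\Lambda_{t,s}$, hence on $l\subset V$. This is impossible. ∎

**Example.** Take $Q=x_0w_1+xw_2+yz$ and $F=x_0^2w_2+x_0xz+g$, with $g$ general without a $z^3$ term. Then $V$ is smooth, by Bertini and a check of differentials along $l$, and $P$ is special. The system $\tau_{P*}|H|$ has multiplicity greater than $2n$ at $P$.

## 4. Curves

**Proposition 4.1.** *We have $\operatorname{mult}_CM\le1$ for every curve $C\subset V$.*

*Proof.* Suppose not. Since $M^2\cdot H=6$, we have $d=\deg C\le5$. By §3, $C$ is neither a line nor a conic in a plane of $Q$.

*Suppose $C$ is planar or spans at least a $\mathbb P^4$.* In the first case $C$ is a plane section of $V$, and we put $r=1$. In the second case $p_a(C)\le d-4\le1$, and we put $r=3$. In both cases $C$ has planar singularities and $\mathcal I_C(r)$ is globally generated; for $r=3$ this follows from the regularity bound of [GLP].

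A general $S\in|rH|$ through $C$ is therefore smooth. We have $M|_S=\gamma C+R$ with $\gamma>1$ and $R$ mobile. Then
$$0\le R^2=6r-2\gamma d+\gamma^2\bigl(2p_a-2-(r-1)d\bigr)<6r-(r+1)d+2p_a-2\le0,$$
a contradiction.

*Suppose $C$ spans a $\mathbb P^3$.* The quadric $K=Q\cap\mathbb P^3$ is irreducible. Let $S$ be a general hyperplane section containing $\mathbb P^3\cap V$.

First let $\mathbb P^3\cap V=C+B$ with $C\not\subset B$. On $K$ we have $C\cdot C'\ge\deg C'$ for each component $C'$ of $B$. The same holds on $S$:

* At a point of $C\cap C'$ where $K$ is smooth, $S$ is smooth too, and the local intersection numbers agree.
* At the vertex of $K$, the surface $S$ is smooth or has an ordinary node. One blow-up shows that the local number on $S$ is at least that on $K$.

So $B\cdot C'\le0$, and Lemma 2.1 applies with $G=C$.

Otherwise $\mathbb P^3\cap V$ is a double structure on a twisted cubic $C$, locally given by an ideal $(z,y^2)$. On $\operatorname{Bl}_CV$, the base scheme of the pencil is a smooth rational curve $\sigma$. The transform of $S$ is a smooth surface with trivial canonical class, so $\sigma^2=-2$. Lemma 2.1 applies to $H\equiv\sigma+E|_S$, where $E$ is the exceptional divisor. ∎

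## 5. The ordinary blow-up

**Proposition 5.1.** *We have $\operatorname{mult}_PM\le2$ for every point $P$.*

*Proof.* If $f_0$ is a multiple of $q_0$, some $\Sigma_t$ has multiplicity at least 3 at $P$. Then $3\operatorname{mult}_PM\le\deg(M\cdot\Sigma_t)=6$. If the greatest common divisor of $q_0$ and $f_0$ is linear, use Lemmas 3.1 and 3.2. So assume that $q_0$ and $f_0$ are coprime.

Let $S\subset Y=\operatorname{Bl}_PV$ be a general member of the tangent pencil. The blow-up $\tilde\Lambda=\operatorname{Bl}_P\Lambda$ is a $\mathbb P^1$-bundle over $\mathbb P^2$ with fibre coordinates $(x_0:u)$. Substituting $(x,y,z,w)\mapsto(ux,uy,uz,u^2w)$ shows that the base scheme of the pencil on $Y$ is
$$B=\{q_0=\Phi=0\}\subset\tilde\Lambda,\qquad \Phi=x_0f_0+ug_0.$$
On $S$ we have $H\equiv B+2E$. By Lemma 2.1 it suffices to prove that $B$ is negative semidefinite.

Write the conic $q_0=0$ as $\sum n_iK_i$, with $d_i=\deg K_i$. Over $K_i$, the equation $\Phi=0$ cuts out a section $\sigma_i$ and fibres $l$ with multiplicities $k_i(l)$. Coprimality gives $\sum_lk_i(l)\le2d_i$. We have
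$$B=\sum n_i\sigma_i+\sum m_ll,\quad m_l=\sum_i n_ik_i(l),\quad B\cdot l=-1,\quad B\cdot\sigma_i=-d_i+\sum_lk_i(l).$$
For a given $l$, put $s_i=\sigma_i\cdot l$ and
$$\alpha_l=-1/l^2=m_l\Big/\Bigl(1+\sum n_is_i\Bigr).$$
The divisor $\Delta=B-\sum\alpha_ll$ has the same support as $B$, and $\Delta\cdot l=0$. We also get $\Delta\cdot\sigma_i\le0$, and hence the proposition, provided that
$$2\alpha_ls_i\ge k_i(l)\quad\text{for all }i,l.\tag{5.1}$$

If $B$ has embedding dimension at most 2 at $\sigma_i\cap l$, then $S$ is smooth there and $s_i=1$. This proves (5.1) when $l$ lies over a smooth point of the conic.

Otherwise choose coordinates with $l=\{y=z=0\}$, $K_1=\{z=0\}$, and $q_0=yz$ or $z^2$. Along $l$, the differential $d\Phi$ is linear in $(x_0:u)$, and it is not identically zero by (2.1). At a zero of $d\Phi$, the projection $Y\to\tilde\Lambda$ is étale. It identifies $S$ locally with $\{\Phi+\theta q_0=0\}$, where $\theta$ has general value at the point. Below, $t_1,t_2$ are nonzero linear forms in $(x_0:u)$.

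**(a) $q_0=yz$ and $k=(1,1)$.** Here $\Phi=yt_1+zt_2+\cdots$. If $t_1,t_2$ are independent, then $s=(1,1)$. Otherwise $S$ has an ordinary node at their common zero, and $s=(\frac12,\frac12)$.

**(b) $q_0=yz$ and $k=(2,1)$.** Here $\Phi=y^2t_1+zt_2+\cdots$. If $t_1,t_2$ are independent, $S$ is smooth at $t_1=0$ and has a node at $t_2=0$. So $s=(1,\frac12)$.

Otherwise $S$ has local equation $z(t+\theta'y+\cdots)+y^2t=0$ with $\theta'$ general. This is an $A_2$ point. The curves $l,\sigma_1$ meet one of its exceptional curves and $\sigma_2$ meets the other. So $s=(\frac23,\frac13)$.

The case $k=(2,2)$ cannot occur, since $d\Phi\not\equiv0$.

**(c) $q_0=z^2$.** Here (5.1) says $s\ge\frac12$. Write $\Phi=y^kt+zh$, and suppose $\Phi$ is singular at $\sigma\cap l$. If $k=1$, then $S$ has a node and $s=\frac12$.

If $k=2$, then $h$ contains the monomial $t$. The Morse lemma with parameter $y$ turns $z(\theta z+h)+y^2t=0$ into $z't'=y^N$, where $z'$ has linear part $z$. We have $N=3$ if $h$ contains $y$, and otherwise $N=4$ by the generality of $\theta$. Since $\operatorname{div}z'=Nl$ and $\operatorname{ord}_\sigma z'\ge2$, we get $s\ge\frac12$.

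In each case (5.1) holds. ∎

## 6. Following a line through a weighted blow-up

It remains to exclude a valuation $v$ with $v(M)>a+b$ and weights $(1,a,b)$, $b\ge2$, in local coordinates $(x,y,\zeta)$ at $P$.

Let $Y$ be the weighted blow-up and $E$ its exceptional divisor, and put $D_r=H-rE$. We write $\operatorname{in}(\cdot)$ for initial forms. A branch of a curve $C$ at $P$ contributes $\min(\operatorname{ord}x,\operatorname{ord}y/a,\operatorname{ord}\zeta/b)$ to $E\cdot C$.

The cycle $M_1\cdot M_2$ of two general members has degree 6. Its strict transform has $E$-degree at least $v(M)^2/ab$. So some irreducible curve $C$ satisfies
$$1\ge\frac{E\cdot C}{\deg C}>\frac{(a+b)^2}{6ab}>\frac23.\tag{6.1}$$
If $a=1$, this gives $b\in\{2,3\}$.

**Lemma 6.1.** *If $a\ge2$, then $a=2$, and the coordinates can be chosen so that the $x$-axis is a line $L\subset V$.*

*Proof.* Linear forms vanishing on the tangent line $L$ of the $x$-axis have $v\ge2$. So the curve in (6.1) is $L$.

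Put $\lambda=E\cdot L$, $\beta=\operatorname{ord}_L\zeta$ and $\mu=\operatorname{mult}_LM\le1$. The monomial valuation with weights $(1,\lambda a,\lambda b)$ is unchanged when $L$ is straightened to the $x$-axis. Its value on $M$ exceeds $\lambda(a+b)$. Lemma 2.2(b) gives $\lambda a<3$, so $a\le4$. Moreover,
$$\beta\ge\lambda b>(a+b)^2/6a\ge b-a/2.$$

If $a=2$, this gives $\beta\ge b$, as required.

If $a=4$, then $\frac23<\lambda<\frac34$. This forces $\lambda=\beta/b\ge(b-1)/b\ge\frac45$, which is absurd.

If $a=3$, then $\frac23<\lambda<1$. So $\operatorname{ord}_Ly\ge3$ and $\beta=b-1\ge3$. Let $\Theta$, of degree $m$, be the initial form of $M$ for the weights $(1,3,\beta)$. It is divisible by $\zeta^\nu$ with $\nu>4+\beta-m$. The quotient has multiplicity at least $\mu$ at the point of $\mathbb P(1,3,\beta)$ given by $L$, where $\zeta\ne0$. Hence $m-\beta\nu\ge3\mu$.

Lemma 2.2(b) gives $m\le1+(\beta+2)\mu$. Together these inequalities yield $(\beta^2+3\beta-1)(\mu-1)>0$, a contradiction. ∎

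Let $\Pi\subset\Lambda$ be the plane tangent to $\zeta=0$ at $P$.

**Lemma 6.2.** *If $a=2$, then $b=3$ and $\Pi\cap V\supset2L$. There are multiple structures $W_2\subset W_3\subset W_4$ on $L\subset Y$, locally of the form $W_j=\{\omega=\eta^j=0\}$, such that every linear form $h$ with $v(h)>j$ vanishes on $W_j$.*

*Proof.* The threefold $Y$ is smooth along $C_0=L$, with coordinates $x$, $y'=y/x^2$, $\zeta'=\zeta/x^b$ near $E$. The bundle $N^*_{C_0}$ has degree $b+3$ and contains $N^*_{L/V}(2P)$. By (2.2), both its summands have positive degree.

Put $d_i=b+1-i$. We construct successive blow-ups and curves $C_0,\dots,C_3$ such that:

* $N_{C_i}^*$ has degree $d_i+2$ and positive summands;
* the strict transform $M^{(i)}$ satisfies $M^{(i)}\cdot C_i<-d_i$;
* $\mu_i=\operatorname{mult}_{C_i}M^{(i)}\le1$.

These hold for $i=0$. By Lemma 2.2(a) they force $N_{C_i}^*=\mathcal O(1)\oplus\mathcal O(d_i+1)$.

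Blow up $C_i$, and let $C_{i+1}$ be the section given by the quotient $\mathcal O(1)$. Its conormal bundle is an extension of $\mathcal O(d_i)$ by $\mathcal O(1)$. Also $M^{(i+1)}\cdot C_{i+1}=M^{(i)}\cdot C_i+\mu_i$ and $\mu_{i+1}\le\mu_i$. This completes the induction.

For $i\ge1$, the conormal bundle of the exceptional divisor containing $C_i$ is a subbundle $\mathcal O(1)\subset N_{C_i}^*$. It therefore maps isomorphically onto the quotient $\mathcal O(1)$. So $C_{i+1}$ misses the strict transform of that divisor.

Locally, then, the $C_i$ lie on the transforms of a smooth surface $\omega=0$. The curves $C_0,\dots,C_{j-1}$ define $W_j$, and $\mathcal I_{W_j}/\mathcal I_{W_{j+1}}\cong\mathcal O(j)$.

By (2.2), the nonzero map $N^*_{L/V}(2P)\to\mathcal O(1)$ is surjective. So near $E$ we may take $\eta=y'$. A linear form $h$ vanishing on $L$ restricts to $W_4$ as
$$h_1(x)\eta+h_2(x)\eta^2+h_3(x)\eta^3.$$
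The first nonzero $h_j$ is a global section of $\mathcal O(j+1)$, and $\operatorname{ord}_xh_j\ge v(h)$. This proves the vanishing statement. In particular, the three forms defining $\Pi$ have $v\ge3$ and vanish on $W_2$.

If $b\ge5$, expanding $h$ in $x,y,\zeta$ gives $\operatorname{ord}h_2\ge4$ and $\operatorname{ord}h_3\ge5$. The three forms then vanish on $W_4$. This is impossible, since a plane section of $V$ has multiplicity at most 3 along a line. ∎

## 7. Plane sections

The remaining weights are $(1,1,2)$, $(1,1,3)$ and $(1,2,3)$. Choose the linear coordinates of §2 so that $\Pi=\{z=w_1=w_2=0\}$.

For $(1,1,3)$ we may take $\zeta=z+\varphi(x,y)$, with $\varphi$ a quadratic form. In the other two cases we may take $\zeta=z$. For $(1,2,3)$, the line $L$ is $\{y=0\}\subset\Pi$.

Put $\Gamma=\Pi\cap V$, and let $S$ be cut out by a general hyperplane containing $\Pi$. It is smooth at $P$, with coordinates $x,y$. Write
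$$M|_S=\sum_{C\subset\Gamma}\gamma_CC+R,\qquad \gamma=\sum\gamma_C\deg C,\qquad m=\operatorname{mult}_PM|_S,$$
with $R$ mobile. The inequality $v(M)>a+b$ has the following consequences.

* **Weights $(1,1,2)$.** We have $m>3$.
* **Weights $(1,2,3)$.** The order of $M|_S$ for the weights $(1,2)$ exceeds 5. In particular $m>\frac52$.
* **Weights $(1,1,3)$.** We have $m>\frac83$. Let $\varphi_S$ be the quadratic part of $\zeta|_S$. If $\varphi_S=0$, then $m>4$.

In the last case, a root of $\varphi_S\ne0$ of multiplicity $j$ is a point of the exceptional curve $e=\{u=0\}$ of $\operatorname{Bl}_PS$. Let $\omega$ be the monomial valuation at this point giving weight $j$ to $u$ and weight 1 to the slope coordinate. Then $\omega(\zeta)\ge3j$, so
$$\omega(M|_S-me)>j(4-m).\tag{7.1}$$
Two curves of $\omega$-value at least $r$ meet there with multiplicity at least $r^2/j$. Such a curve meets a smooth curve transversal to $e$ with multiplicity at least $r/j$.

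**Lemma 7.1.** *We have $\Pi\subset Q$.*

*Proof.* Otherwise $\Pi\cap Q$ is a pair of lines through $P$, possibly equal.

If $\Gamma$ is generically reduced along a line $l$, the forms defining $\Pi$ generate $N_l^*(1)$ generically and have rank at least 1 everywhere. So $S$ is smooth along $l$, and $l^2=-2$. If $\Gamma=2l$, then $\Gamma$ is Cartier on $S$ and $H-\Gamma$ is a free pencil, so $l^2=-\frac12$. In every case
$$0\le R^2\le6-2\gamma-\gamma^2/2,\tag{7.2}$$
and so $\gamma\le2$.

Now $R^2\ge(m-\gamma)^2$, and $(3-\gamma)^2$ exceeds the right side of (7.2) by at least $\frac13$. Hence $m<3$, which excludes $(1,1,2)$.

For $(1,2,3)$ we have $R^2\ge(5-2\gamma)^2/2$. For $(1,1,3)$, (7.1) and Cauchy–Schwarz give
$$R^2\ge(m-\gamma)^2+\tfrac12\max(8-2m-\gamma,0)^2\ge(8-3\gamma)^2/6.$$
These bounds exceed the right side of (7.2) by at least $\frac1{10}$ and $\frac16$ respectively. ∎

Thus $\Gamma=\{x_0f_\Pi+g_\Pi=0\}$ is a plane cubic singular at $P$. The quadric $Q\cap\langle S\rangle$ has rank 4, with vertex off $V$. So $\Gamma$ and $\Gamma'$ move in free pencils on $S$, and for each component $C$ of $\Gamma$,
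$$\Gamma\cdot C=0,\qquad\Gamma'\cdot C=\deg C.$$

If $f_\Pi\ne0$, exactly one component of $\Gamma$ is not a line through $P$. Let $\gamma''$ be its coefficient in $M|_S$. If $f_\Pi=0$, put $\gamma''=0$. Intersecting $R$ with the cubic $\Gamma'$ through $P$ gives $3-\gamma\ge\operatorname{mult}_PR$, that is,
$$m+\gamma''\le3.\tag{7.3}$$
**This excludes the weights $(1,1,2)$.**

Write $q_0=z(A+dz)$, with $A$ linear in $x,y$. Let $\Sigma\neq T$ be a member of the tangent pencil. Its general residual cubic $\Gamma'$ misses $P$. For a line $l\subset\Gamma$, let $k_l$ be its multiplicity in $\Gamma$, and put $c_l=\Gamma'\cdot l\in[0,1]$, computed on $\Sigma$.

**Lemma 7.2.**

(a) *If $A=0$, then $c_l=\frac12$.*

(b) *If $A\ne0$, the vertex $p$ of $Q\cap\langle\Sigma\rangle$ lies on $l_0\setminus P$, where $l_0=\{A=0\}\subset\Pi$. If $p\notin l$, then $c_l=1$.*

(c) *In (b), suppose $k=k_{l_0}\ge2$ and $p$ lies on no other component of $\Gamma$. Then $c_{l_0}\ge\frac12$, and $c_{l_0}=k/(k+1)$ for general $\Sigma$.*

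*Proof.* In (a) the quadric has rank 3, so $2\Gamma'\equiv H$. In (b) it has rank 4, and $\Gamma$ moves in a pencil whose general member meets $\Pi$ at most in $p$.

For (c), write the quadric near $p$ as $yz=wt$, with $\Pi=\{z=w=0\}$ and $t$ a parameter on $l_0$. Then $\Gamma'$ lies in a plane $\{y=\alpha t,\ w=\alpha z\}$, and
$$F=y^k\cdot\text{unit}+zF_z+wF_w,\qquad(F_z,F_w)(p)\ne0.$$
On $l_0$, the coefficient $F_z$ is a quadratic form vanishing at $P$. It is nonzero by (2.1).

Suppose $F_z(p)\ne0$, as happens for general $\Sigma$. Eliminating $z$ gives $wt'=y^{k+1}$. Then $\operatorname{div}w=(k+1)l_0$ and $\operatorname{ord}_{\Gamma'}w=k$, so $c_{l_0}=k/(k+1)$.

Otherwise $F_z$ has a simple zero at $p$. Eliminating $w$ gives $z(y+t^2+\cdots)+ty^k=0$ up to units. This is the singularity $y'z'=t^{2k+1}$, and $y'$ has order 1 on $\Gamma'$ and order 2 on $l_0$. So $c_{l_0}=(2k-1)/(2k+1)$. ∎

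## 8. The weights (1,1,3)

Here $\frac83<m\le3$, so $\varphi_S\ne0$. We have $\varphi_S=\varphi+cf_\Pi$ with $c$ general.

**Step 1. Every root of $\varphi_S$ is a tangent direction of $\Gamma$ at $P$.**

Put $r=\operatorname{mult}_PR\ge m-\gamma$. On $\operatorname{Bl}_PS$, the strict transform $\tilde R$ satisfies
$$\tilde R^2\le6-2\gamma-r^2\le7-2m\le(4-m)^2.$$
By (7.1), a root off the strict transform of $\Gamma$ would contribute more than $(4-m)^2$.

**Step 2. We have $f_\Pi=0$.**

Otherwise Step 1 shows that $\varphi_S$ is proportional to $f_\Pi$. The curve in (6.1) is a line of $\Gamma$ through $P$, because curves outside $\Pi$ have ratio at most $\frac12$, and conics and cubics in $\Pi$ have ratio at most $\frac23$.

Suppose $\Gamma=l+C$ with $C$ a smooth conic. By (7.1),
$$2-m+3\gamma''-\gamma_l=\tilde R\cdot C>4-m-\gamma''-\gamma_l,$$
so $\gamma''>\frac12$.

Suppose $\Gamma=l_1+l_2+l''$ with $P\notin l''$, allowing $l_1=l_2$. Let $\gamma'$ be the sum of the coefficients of the distinct lines through $P$. Intersecting $\tilde R$ with these lines and using (7.1) gives $2\gamma'>3+\gamma''$. Also $R\cdot l''=1-\gamma'+2\gamma''\ge0$. Hence $\gamma''>\frac13$.

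Both conclusions contradict (7.3).

**Step 3.** Now $\Gamma=\sum k_ll$ consists of lines through $P$. We have $\varphi\ne0$, and every root of $\varphi$ is a root of $g_\Pi$. Write $f_0=z(\ell+d'z)$, with $\ell$ linear in $x,y$.

Let $Y_2$ be the blow-up with weights $(1,1,2)$ in $x,y,z$, with exceptional divisor $E_2=\{u=0\}$. Let $\beta\subset E_2$ be the curve $\zeta=0$, which is locally $\{u=\zeta'=0\}$ with $\zeta'=\zeta/u^2$. Then
$$\text{a function with }v\ge N\text{ pulls back into }(u,\zeta')^N.\tag{8.1}$$
There are three cases.

### Case 1: $A\ne0$ and $g_\Pi\ne\varphi\cdot(\ell-tA)$ for all $t$

Work on a general $\Sigma_t\subset Y_2$. It meets $\beta$ where $\varphi\cdot(\ell-tA)=g_\Pi$, and one of these points moves with $t$.

Put $m_2=\operatorname{ord}_{E_2}M$, so that $1\le m_2\le m\le3$. Let $R'$ be the mobile part of $M|_{\Sigma_t}$. The moving point lies on no fixed curve of $(M-m_2E_2)|_{\Sigma_t}$. So (8.1) gives $R'^2>(4-m_2)^2$.

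On this surface $H-2E_2\equiv\Gamma+\Gamma'$, and the lines are disjoint. Thus $k_ll^2=-1-c_l$. Put
$$N=\Gamma'+\sum\frac{k_lc_l}{1+c_l}\,l,\qquad\vartheta=\sum\frac{k_lc_l}{1+c_l}.$$
Then $N\cdot l=0$ for each line, so $N$ is nef. Lemma 7.2 gives $1\le\vartheta\le\frac32$. Therefore
$$N^2=3-\vartheta\ge\tfrac32,\qquad N\cdot R'\le3-(m_2-1)\vartheta\le4-m_2.$$
The Hodge index theorem gives $R'^2\le\frac23(4-m_2)^2$, a contradiction.

### Case 2: $g_\Pi=\varphi\ell'$ with $\ell'=\ell-tA$ for some $t$

The surface $\Sigma=\Sigma_t$ has local equation $\Phi=\ell'\zeta+zh$, with $h\in(z)+\mathfrak m_P^2$. We claim there is a weighted blow-up $Y'$, with valuation $v'\ge v$ and exceptional divisor $E'$, such that:

* $\operatorname{in}z=-\varphi$ is coprime to $\operatorname{in}\Phi$;
* the lines of $\Gamma$ are disjoint on $Y'$;
* $\lambda_l=E'\cdot l\ge\frac23$, with $\lambda_l=1$ unless $l=\{\ell'=0\}$.

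If $\ell'\nmid\varphi$, take $Y'=Y$.

Otherwise let $\ell'=y$. The Morse lemma with parameter $x$ gives $\Phi=y'z'-x^N\cdot\text{unit}$, where $N\ge4$ and $z'$ has linear part $z$. Since $v(\Phi)\ge4$, we have $v(z')=3$. Take the weights $(1,1,N-1)$ in $(x,y',z')$.

Only the line $y=0$ needs checking. Along it $\partial\Phi/\partial y=0$, so $i=\operatorname{ord}y'<\operatorname{ord}z'=N-i$. Thus $i$ is the order of vanishing of $d\Phi$ at $P$ along the line, and $i\le3$ by (2.2). So $\lambda_l=(N-i)/(N-1)\ge\frac23$, which proves the claim.

On $\Sigma\subset Y'$ we have $H-2E'\equiv\Gamma+\Gamma'$, so $-k_ll^2=2\lambda_l-1+c_l$. Since $v'(M)>4$, the coefficient $\rho_l$ of $l$ in $M|_\Sigma$ satisfies
$$\rho_l>k_l\,\frac{4\lambda_l-1}{2\lambda_l-1+c_l}.$$
If $c_l\ge\frac12$, this gives $\rho_lc_l>k_l$. If that holds for every line, then $3=M\cdot\Gamma'\ge\sum\rho_lc_l>3$, a contradiction.

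Otherwise, by Lemma 7.2, $k_{l_0}=1$ and the other lines have $c_l=1$.

If $\varphi$ does not vanish on $l_0$, those lines have $\lambda_l=1$, and they alone contribute more than 3 to $M\cdot\Gamma'$.

If $\varphi$ vanishes on $l_0$, they contribute more than $\frac52$. The point $p$ contributes at least $\operatorname{mult}_{l_0}M$, which exceeds $\frac35$ by Lemma 2.2(b). The total again exceeds 3, a contradiction.

### Case 3: $A=0$ and $g_\Pi\ne\varphi\ell$

Now $Q$ has rank 5, and we may write $q=z^2+w_2(x+\cdots)$, where the dots are terms in $z,w_2$. Since the vertex is not on $V$, we have $x\nmid g_\Pi$.

Work on $T\subset Y_2$. The curve
$$e=E_2|_T=\{z^2=x(z\ell+g_\Pi)\}$$
is integral, and $e^2=-2$. The form $w_2$ gives $H-3e\equiv2\Gamma$, so $l^2=-1/k_l$.

Let $m'\ge1$ be the coefficient of $e$ in the pullback of $M|_T$. Then
$$M|_T=m'e+(m'-1)\Gamma+R',\qquad R'\ge0,\qquad R'\cdot e=3-m'\ge0.$$

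The points of $e\cap\beta$ correspond to the roots of the quartic form
$$\chi=\varphi^2+x(\ell\varphi-g_\Pi).$$
Take such a point, of multiplicity $j$. Put $k=k_l$ if it lies on a line $l$ of $\Gamma$, and $k=0$ otherwise.

Since $u,\zeta'$ is a regular sequence on $T$, (8.1) shows that $M|_T-m'e$ meets $e$ at this point with multiplicity greater than $(4-m')j$. Hence
$$(4-m')j<(m'-1)k+3-m',$$
which forces $j<2k$.

Suppose $j=k=1$. Then $\varphi$ vanishes on $l$, so $l$ is an axis for $v$. On $Y$, the surface $T\equiv D_4$ has initial form $\chi$, so it is smooth at $l\cap E$. It is smooth at every other point $p\in l$ too: otherwise $T_pV=T_PQ\cap T_pQ=\Lambda$, and $\Gamma$ would be singular at $p$.

So $N^*_{l/Y}$, which has degree 5, has a subbundle $\mathcal O(3)$ and equals $\mathcal O(2)\oplus\mathcal O(3)$. The strict transform of $M$ has degree less than $-3$ on $l$. By Lemma 2.2(a), this contradicts Proposition 4.1.

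Thus every point of $e\cap\beta$ lies on the unique multiple line, say $y=0$. Then $j=4$ and $k=3$. So $\chi$, $g_\Pi$ and $\varphi$ are multiples of $y^4$, $y^3$ and $y^2$. Hence $x(\ell\varphi-g_\Pi)$ is a multiple of $y^4$, and it must vanish. This contradicts the hypothesis of Case 3.

**The weights $(1,1,3)$ are excluded.**

## 9. The weights (1,2,3)

Since $2L\subset\Gamma$, we can write
$$F=x_0^2w_2+y^2(\alpha_0x_0+\alpha_1x+\alpha_2y)+xz(\delta_0x_0+\delta_1x)+F',$$
with $F'\in(yz,z^2)+(w_1,w_2)(x,y,z,w_1,w_2)$. Write $A=A_1x+A_2y$.

Both $w_1$ and $w_2$ have $v\ge4$, so they vanish on $W_3$. Thus $\Lambda\cap V$ has multiplicity at least 3 along $L$, and therefore
$$A_1=0\quad\text{or}\quad\Gamma=3L.\tag{9.1}$$

### Case 1: $\alpha_0\ne0$

Here $\Gamma=2L+l''$ with $P\notin l''$, and $A_1=0$. Work on a general $\Sigma_t\subset Y$. Put $s=L\cdot l''$, $c=c_L$ and $c''=c_{l''}$.

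The local computations (b) and (c) of §5 apply at $L\cap l''$. They use only that $F|_\Pi=y^2t$ there, and that $d(F|_\Lambda)$ has at most a simple zero there along $L$. Together with Lemma 7.2 they give:

* if $A\ne0$, then $(c,c'')=(\frac23,1)$ and $s\ge\frac23$;
* if $A=0$, then $(c,c'')=(\frac12,\frac12)$ and $s\ge\frac12$.

From $D_3\equiv2L+l''+\Gamma'$ we get $2L^2=-(2+s+c)$ and $l''^2=1-2s-c''$. Let $\rho,\rho''$ be the coefficients of $L,l''$ in $M|_{\Sigma_t}$. Intersecting the residual divisor with these two lines gives
$$\rho(2+s+c)>8+2s\rho'',\qquad\rho s\le1+\rho''(2s+c''-1).\tag{9.2}$$

By (7.3) and $m>\frac52$, we have $\operatorname{mult}_{l''}M<\frac12$. The base scheme of the pencil has multiplicity $1/c''$ along $l''$, so $\rho''\le1/(2c'')$.

Eliminating $\rho$ from (9.2) now gives $s<\frac8{13}$ if $A\ne0$, and $s<\frac12$ if $A=0$. Both are contradictions.

### Case 2: $\alpha_0=0$ and $A_1\ne0$

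By (9.1), $\alpha_1=0$ and $\alpha_2\ne0$. Change $x$ so that $q_0=xz$. Choose $\Sigma=\Sigma_t$ so that the term $xz$ cancels from its local equation. That equation is then
$$z(\varepsilon x^2+\varepsilon'y)+\Phi_6+\cdots,$$
where $\Phi_6$ has weight 6 and contains $y^3$. On $\Sigma$ we have $w_1=xz\cdot\text{unit}$.

On $\Sigma\subset Y$, the form $w_1$ gives
$$D_4\equiv3L+\Gamma_2+B_E,$$
where $\Gamma_2$ is the cubic in the plane $x=0$ and $B_E$ is effective and exceptional.

We claim that $B_E\le E|_\Sigma$. If $\varepsilon=\varepsilon'=0$, then $B_E=0$, since $\Phi_6$ is coprime to $xz$. Otherwise, let $u$ be a local equation of $E$. At the generic point of a component of $B_E$, the surface is $z(\varepsilon x^2+\varepsilon'y)=u\cdot\text{unit}$ in the coordinates of $Y$. So $\operatorname{ord}(xz)\le\operatorname{ord}u$ there, as claimed.

The cubic $\Gamma_2$ is singular at $P$ and meets the line $z=0$ only at $P$. So each of its branches there has $\operatorname{ord}z\le2\operatorname{ord}y$. Hence $D_4\cdot C\le0$ for each component $C$ of $\Gamma_2$. Also $D_4\cdot L=-3$.

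Therefore $3L+\Gamma_2$ is negative semidefinite. Since $v(M)>5$, Lemma 2.1 with $G=4E+B_E\le5E$ gives a contradiction.

### Case 3: $\alpha_0=A_1=0$

Now $v(w_1)\ge5$, so $w_1$ vanishes on $W_4$. The form $q$ contains $xw_2$, because $Q$ is smooth along $L$.

We first show that $\delta_0=0$. Otherwise $\delta_0x_0+\delta_1x$ vanishes at a point $P'\in L\setminus P$. Near $P'$, the function $y$ generates the nilradical of $W_4$, and $z=e_2y^2+e_3y^3$ on $W_4$, with $e_2,e_3$ regular on $L$.

The equation $F=0$ modulo $y^3$ gives $\alpha_1=0$ at $P'$, and then $e_2=0$. Next, $Q=0$ gives $w_2=0$ on $W_4$. Finally, $F=0$ modulo $y^4$ gives $\alpha_2=0$ at $P'$. Then $\Pi\subset V$, which is absurd.

So $\delta_0=0$, and $\delta_1\ne0$ by (2.1). Thus $v(w_2)=5$, and
$$-\operatorname{in}w_2=\alpha_1xy^2+\delta_1x^2z+\delta_2yz.$$

We choose a surface $\Sigma\subset Y$ and a divisor $B\equiv D_5$ on it.

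* **If $A\ne0$,** change $y$ so that $q_0=yz$. Take $\Sigma=\Sigma_0$ and cut it with $w_1$. Then $B=\Gamma+L+\sigma+B_E$. Here $\sigma$ is a conic $\delta_1x^2+z\cdot(\text{linear})=0$ in the plane $y=0$. Each component $C$ of $\sigma$ has $E\cdot C=\frac13\deg C$ and meets $E$ only at $(0:0:1)$.
* **If $A=0$,** take $\Sigma=T$ and cut it with $w_2$. Then $B=2\Gamma+B_E$. The initial form of $T$ is a combination of $z^2$ and $x\operatorname{in}w_2$, with nonzero coefficients.

In both cases $D_5$ is negative on every non-exceptional component of $B$.

If $\alpha_1\ne0$, the initial forms of $w_1$ and $w_2$ are coprime. Then $B_E=0$, and $B$ is negative definite.

If $\alpha_1=0$, their only common factor is $z$, so $B_E$ is supported on $e=\{z=0\}\subset E$. Since $\alpha_2\ne0$, the coordinate $z/x^3$ vanishes to order one along $e$ on $\Sigma$. Hence
$$B=4L+e+\sigma\quad\text{or}\quad B=6L+2e,$$
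with $\sigma$ disjoint from $L\cup e$. From $L\cdot e=1$, $D_5\cdot L=-4$ and $D_5\cdot e=\frac52$ we obtain
$$(L^2,e^2)=\left(-\tfrac54,-\tfrac32\right)\quad\text{or}\quad\left(-1,-\tfrac74\right).$$
So $B$ is again negative definite.

Lemma 2.1 with $G=5E$ gives a contradiction.

All maximal singularities are now excluded. So $(V,\frac1n\mathcal M)$ is canonical, and the Theorem follows from the reduction in §2. ∎
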